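# The ergodic hypothesis and generalized thermalization for the Toda lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every space-time invariant state of the infinite Toda lattice with finite relative entropy per site is a mixture of generalized Gibbs ensembles (GGEs). The same holds for every long-time limit of a translation-invariant state of finite entropy. Under an integrability condition on the conserved quantities, the GGE is unique and explicit, and ergodic initial data converge to it along a set of times of density one. This covers all i.i.d. data of finite entropy. There is no noise and no small parameter.

## 1. Introduction

The Toda lattice is the flow
$$\dot p_n=a_{n-1}^2-a_n^2,\qquad \dot r_n=p_{n+1}-p_n,\qquad a_n=e^{-r_n/2},\quad r_n=q_{n+1}-q_n,$$
on configurations $X=(p_n,r_n)\in\Omega=(\mathbb R^2)^{\mathbb Z}$. It preserves the spectrum of the Lax matrix
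$$(Ju)_n=a_{n-1}u_{n-1}+p_nu_n+a_nu_{n+1}.$$
Spohn [16] introduced the invariant ensembles
$$Z^{-1}\exp\Big(-\operatorname{tr}V(J)-P\sum r_n\Big)\,dp\,dr. \tag{1.1}$$
Generalized hydrodynamics rests on two hypotheses: these ensembles exhaust the reasonable stationary states, and other states relax to them. We prove both, in the forms stated below.

**Previous results.** Guionnet and Memin [10] proved a large deviation principle for the spectrum under (1.1). Grava, Guionnet, Kozlowski and Little [9] obtained an explicit rate function. At thermal equilibrium, Aggarwal [1, 2] identified localized eigenvectors of $J$ with quasiparticles and found their velocities, and Aggarwal and Nicoletti [3] treated fluctuations.

Out of equilibrium, the strongest result I know is the hydrodynamic limit of Aggarwal and Nicoletti [4]. It describes conserved densities and quasiparticle trajectories for independent initial data of sufficiently small density. I know of no earlier result that classifies the stationary states, or that proves convergence of the full local law to a GGE. Such classifications are known for the ideal gas [6] and for Hamiltonian systems with added noise [7, 15].

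### Definitions

A *state* is a translation-invariant probability measure on $\Omega$. *Ergodic* refers to translations and *stationary* to time. Let $\mathfrak m$ be the law on $\mathbb R^2$ with density proportional to $\exp(-p^2/2-e^{-r}-r)$. A state $\mu$ is *regular* if
$$h(\mu)=\sup_n n^{-1}H(\mu_{[1,n]}\,|\,\mathfrak m^n)<\infty .$$
We write $\mu_t$ for its evolution.

Let $\sigma_0$ be the spectral measure of $J$ at site $0$, and write $U_\zeta(z)=\int\log|z-\lambda|\,\zeta(d\lambda)$. The conserved quantities of $\mu$ are $\nu=\mathbb E\sigma_0$ and $\bar r=\mathbb Er_0$. We will see that $\nu$ has a density, also written $\nu$. For ergodic $\mu$, the Thouless formula says that the Lyapunov exponent is
$$\gamma=\bar r/2+U_\nu\ge0.$$

Suppose that $Ju=\lambda u$, and that $c_n>0$ satisfies $c_n-c_{n-1}=\kappa u_n^2$ for a constant $\kappa$. The double commutation transform [8] is the configuration $X^c$ given by
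$$a^c_n=a_n\frac{\sqrt{c_{n-1}c_{n+1}}}{c_n},\qquad p_n^c=p_n+\kappa\Big(\frac{a_nu_nu_{n+1}}{c_n}-\frac{a_{n-1}u_{n-1}u_n}{c_{n-1}}\Big).$$
If $u$ is square summable at $-\infty$ only, put $I_n=\sum_{m\le n}u_m^2$ and normalize $u$ by $I_0=e^\theta$. Then $\operatorname{Ins}_{\lambda,\theta}X=X^{1+I}$ has one new eigenvalue, $\lambda$. It is $X$ with a soliton of phase $\theta$ inserted.

**Definition.** A *GGE with activity $\rho$* is a regular ergodic state with almost surely pure point spectrum such that, for all measurable $F\ge0$,
$$\mathbb E\sum_{\lambda\in\operatorname{eig}J}F(X,\lambda)=\iint \mathbb E\,F(\operatorname{Ins}_{\lambda,\theta}X,\lambda)\,\rho(\lambda)\,d\lambda\,d\theta. \tag{1.2}$$

This is the Gibbs property in the form of Mecke and Georgii–Nguyen–Zessin. It says that the solitons form an ideal gas.

### Results

**Theorem 1 (ergodic hypothesis).** If $\mu$ is regular, every weak limit point of $\mu_t$ as $t\to\infty$ is a mixture of GGEs. In particular, every regular stationary state is a mixture of GGEs.

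**Theorem 2 (uniqueness).** A GGE with activity $\rho$ satisfies $\nu=2\gamma\rho$. If
$$\int\rho\,\log(2+|\lambda|+\rho)\,d\lambda<\infty, \tag{$*$}$$
then it is the only GGE with activity $\rho$, and we denote it by $G_\rho$. It has the following description. Take a Poisson process of points $(\lambda,w)$ with intensity $\rho(\lambda)d\lambda\,e^{-w}dw/w$. Almost surely, the empirical distribution of the translates of the Jacobi coefficients of $\sum w\delta_\lambda$ converges to $G_\rho$.

**Theorem 3 (generalized thermalization).** Let $\mu$ be regular and ergodic, and suppose $\nu=2\gamma\rho$ with $\rho$ satisfying $(*)$. Then $G_\rho$ exists, is stationary, and has the same $\nu$ and $\bar r$ as $\mu$. Moreover, $\mu_t\to G_\rho$ weakly as $t\to\infty$ outside a set of times of density zero. The hypothesis holds for every regular i.i.d. state.

**Corollary 4 (superexponential local equilibrium).** Run the lattice on $\mathbb Z/N\mathbb Z$ from $\mathfrak m^N$. Let $\mathcal R_N$ be the empirical distribution of the configuration seen from a uniform site at a uniform time in $[0,T_N]$, where $T_N\to\infty$. If a closed set $\mathcal F$ of states contains no mixture of GGEs, then
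$$N^{-1}\log\mathbb P(\mathcal R_N\in \mathcal F)\to-\infty.$$

Our definition agrees with the usual one. For confining polynomial $V$, the ensembles (1.1) have a regular, ergodic, stationary limit [16], which is a GGE by Theorem 1. The relation $\nu=2\gamma\rho$ is then the thermodynamic Bethe ansatz relation of [10, 16], where $\rho/P$ is the equilibrium density of the high-temperature $\beta$-ensemble. So this limit is $G_\rho$. For quadratic $V$, the description in Theorem 2 agrees with [14]. These remarks are not used in the proofs.

**Method.** An exact identity shows that two eigenvectors can meet only a bounded number of times. A finite amount of entropy therefore cannot keep a soliton tied to its changing neighbours (Section 4). Hidden symmetries then force its phase to be uniform (Section 5). Section 6 proves uniqueness. Section 7 uses compensated compactness, in the manner of Murat and Tartar, to exclude nontrivial mixtures.

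## 2. Preliminaries

### 2.1 The infinite system

The functional $h$ is affine, has compact level sets, and satisfies $\mathbb E(p_0^2+a_0^2+|r_0|)\le C(1+h)$. Almost all ergodic components of a regular state are regular.

Regular states live on the set where $|p_n|+a_n=O(|n|^{3/4})$. There $J$ is essentially self-adjoint by Carleman's criterion [19]. Hence:

* a solution of $Ju=zu$ that is square summable at one end is unique up to a scalar;
* the Wronskian $W_n(w,u)=a_n(w_{n+1}u_n-w_nu_{n+1})$ of two solutions square summable at the same end tends to zero there;
* spectral measures depend continuously on $X$, also along approximations by finite matrices.

On this set the dynamics is the limit of that of finite open chains [1, Prop. 4.7]. Indeed, an open chain conserves $\|J\|$. By Picard iteration, two chains whose matrix entries are bounded by $B$ and agree within distance $d$ of a site differ there at time $t$ by at most $CB(CBt)^d/d!$.

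By Chebyshev's inequality, this approximation is uniform in probability over states of bounded mean energy. Thus $\mu\mapsto\mu_t$ is continuous on such states. Also, $\mu_t$ is the limit of the open chain on $[1,N]$ seen from a uniform site.

In that chain, volume and energy are conserved and $\mathbb E\sum r_n$ changes by $O(t\sqrt N)$. Its relative entropy at time $t$ is therefore at most $Nh(\mu)+O(t\sqrt N)$. It follows that $h(\mu_t)\le h(\mu)$.

We call $X$ *left-generic* for $\mu$ if the empirical distribution of its translates over $[-n,0]$ tends to $\mu$. *Right-generic* is defined similarly.

### 2.2 Open chains

Let $\lambda_k,\psi_k$ be the eigenvalues and unit eigenvectors of an open chain, and put $\varphi_k=\log\psi_k(1)^2-q_1$. The following facts are classical [5, 13, 19]. The map $(p,q)\mapsto(\lambda,\varphi)$, with ordered eigenvalues, is a bijection preserving Lebesgue measure. The flow is $\dot\varphi_k=-\lambda_k$. Eigenvectors evolve by
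$$2\dot\psi(n)=a_{n-1}\psi(n-1)-a_n\psi(n+1). \tag{2.1}$$
Finally,
$$e^{-(q_1+\dots+q_n)}=\tau_n=\sum_{|S|=n}\ \prod_{k\in S}e^{\varphi_k}\prod_{j<k\in S}(\lambda_j-\lambda_k)^2 .$$

The normalized summands form the determinantal process with projection kernel $K_n(j,k)=\sum_{m\le n}\psi_j(m)\psi_k(m)$. Write $K_n(k)=K_n(k,k)$ and $\partial_k=\partial/\partial\varphi_k$. Then
$$\partial_k\log\tau_n=K_n(k),\qquad \partial_jK_n(k)=\delta_{jk}K_n(k)-K_n(j,k)^2.$$
With $\mathcal J_k(n)=a_n\psi_k(n)\psi_k(n+1)$, we get
$$\partial_kq_n=-\psi_k(n)^2,\qquad \dot K_n(k)=-\mathcal J_k(n),\qquad \partial_kp_n=\mathcal J_k(n)-\mathcal J_k(n-1). \tag{2.2}$$
Since $\sum_j|\partial_jK_n(k)|=2K_n(k)(1-K_n(k))$, we have a Harnack inequality:

**(H)** If each $\varphi_j$ changes by at most $\Delta$, the mass of $\psi_k^2$ outside any interval changes by a factor of at most $e^{2\Delta}$.

The next lemma is an analogue of the interaction Morawetz identities of dispersive PDE.

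**Lemma 2.1.** We have
$$\frac d{dt}\sum_{m,n}\operatorname{sgn}(n-m)\,\psi_j(m)^2\psi_k(n)^2=(\lambda_k-\lambda_j)\sum_n\psi_j(n)^2\psi_k(n)^2 .$$
Consequently, $|\lambda_k-\lambda_j|\int_{\mathbb R}\sum_n\psi_j(n)^2\psi_k(n)^2\,dt\le2$.

*Proof.* By (2.2) and summation by parts, the derivative equals
$$\sum_n\psi_j(n)^2\big(\mathcal J_k(n)+\mathcal J_k(n-1)\big)-\sum_n\psi_k(n)^2\big(\mathcal J_j(n)+\mathcal J_j(n-1)\big).$$
The eigenvalue equation gives $\mathcal J_k(n)+\mathcal J_k(n-1)=(\lambda_k-p_n)\psi_k(n)^2$. The differentiated sum lies in $[-1,1]$. ∎

### 2.3 Moving one soliton

We recall the algebra of double commutation [8; 19, Ch. 11]. Let $Jw=zw$. Let $\omega$ satisfy $\omega_n-\omega_{n-1}=u_nw_n$ and $(z-\lambda)\omega_n=W_n(w,u)$. When $u$ and $w$ are both square summable at $-\infty$, we take $\omega_n=\sum_{m\le n}u_mw_m$. Then
$$w^c_n=\frac{c_nw_n-\kappa u_n\omega_n}{\sqrt{c_{n-1}c_n}}$$
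solves $J^cw^c=zw^c$. For two such solutions,
$$w_n^c\tilde w_n^c=w_n\tilde w_n-\kappa\Big(\frac{\omega_n\tilde\omega_n}{c_n}-\frac{\omega_{n-1}\tilde\omega_{n-1}}{c_{n-1}}\Big). \tag{2.3}$$
At an end where $c_n\to\infty$ and $w$ is square summable, Cauchy–Schwarz gives $\omega_n^2/c_n\to0$. Transforms at the same $\lambda$ compose by multiplying the sequences $c$, using the solution $u_n/\sqrt{c_{n-1}c_n}$ for $X^c$. In particular $(X^c)^{1/c}=X$.

Let $\psi$ be a unit eigenvector with eigenvalue $\lambda$, and let $K_n=\sum_{m\le n}\psi(m)^2$. Define
$$X^0=X^{1-K},\qquad X^\infty=X^K,\qquad T_sX=X^{1+(e^s-1)K}.$$
The first two remove the eigenvalue. For $X^0$ we have $I_n=K_n/(1-K_n)$. With $\theta=\log I_0$, this gives
$$T_sX=\operatorname{Ins}_{\lambda,\theta+s}X^0.$$
Since $K_n\to0$ at $-\infty$, the configuration $X^0$ is left-generic for a state whenever $X$ is. Likewise $X^\infty$ is right-generic whenever $X$ is.

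We also use the transforms $D_\lambda^-$ and $D^+_\lambda$. They are given by $c_n=\sum_{m\le n}u_m^2$ and $c_n=\sum_{m>n}u_m^2$, with $u$ square summable at the corresponding end. They are mutually inverse when $\lambda$ is not an eigenvalue, and $X^\infty=D_\lambda^-X^0$.

On triples $(X,\lambda,\psi^2)$, with $\psi^2\in\ell^1$, define
$$\mathsf M_\mu=\mu(dX)\sum_{\lambda\in\operatorname{eig}J}\delta_{(\lambda,\psi_\lambda^2)},\qquad \mathsf P_\mu=\psi(0)^2\,\mathsf M_\mu .$$
The measure $\mathsf M_\mu$ is locally finite and is the sum of the translates of $\mathsf P_\mu$. The spectrum is pure point if and only if $\mathsf P_\mu$ has mass one. Let $\mathsf P^0_\mu$ be the law of $(X^0,\lambda)$ under $\mathsf P_\mu$.

## 3. Finite entropy implies localization

**Lemma 3.1.** Consider a random open chain of length $n$ with relative entropy $H$ with respect to $\mathfrak m^n$. Take $q_1$ independent and uniform on $[0,1]$, and label the eigenvalues at random. Then $(\lambda_k,\varphi_k/n)_{k\le n}$ has relative entropy at most $C(n+H)$ with respect to $(\text{Gaussian}\otimes\text{Laplace})^{\otimes n}$.

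*Proof.* By volume preservation, its differential entropy is at least
$$-H-Cn+\log n!-n\log n\ge-H-C'n.$$
The entropy inequality bounds $\mathbb E\sum\lambda_k^2$ and $\mathbb E\sum|r_m|$ by $C(n+H)$. The identity $\psi_k(1)\psi_k(n)=\prod_{m<n}a_m/\prod_{j\ne k}(\lambda_k-\lambda_j)$ gives
$$|\varphi_k|\le1+\sum_m|r_m|+2\sum_j(|\lambda_j|+|\lambda_k|).$$
Hence $\mathbb E\sum|\varphi_k|/n\le C(n+H)$, and the claim follows. ∎

By superadditivity and lower semicontinuity, the measure $\nu$ of a regular state has finite entropy relative to the Gaussian. So it has a density in $L\log L$, and $\gamma$ is continuous.

Write $b=C(1+H/n)$. We need two more consequences.

**(a)** For $1/n\le\delta\le1/4$, the expected fraction of $k$ with $\max(\psi_k(1)^2,\psi_k(n)^2)>e^{-\delta n}$ is at most $b/\log(1/\delta)$. To see this, apply the entropy inequality to the event $|\varphi_k|/n\le2\delta$, and use reflection.

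**(b)** The expected fraction of eigenvalues within $n^{-2}$ of another is at most $b/\log n$. Indeed, let $Z$ count the $k$ having such a neighbour with a smaller label. Under the product law, $\mathbb En^Z\le3^n$. So under our law $\mathbb EZ\le bn/\log n$. The number in question is at most $3Z$.

**Lemma 3.2.** Given $h,\varepsilon>0$, there are $c>0$ and $n_*$ with the following property. Let $n\ge n_*$ and $N\ge n^2$, and take an open chain of length $N$ with relative entropy at most $hN$. In expectation, all but $\varepsilon N$ eigenvectors have mass at most $e^{-cn}$ outside some interval of length $n$.

*Proof.* Put $n_i=n^{2^i}$ for $0\le i\le l$, where $n_l^2\le N<n_l^4$, and put $n_{l+1}=N$. Form nested partitions into blocks of lengths $n_i$, ignoring at most $\sqrt N$ sites at the levels $i\le l$. Let $\delta_0=\delta$ and $\delta_i=n_i^{-1/4}$ for $i\geq1$.

Call an eigenvector of a level-$i$ block *good* if:

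* its squared end values are at most $e^{-\delta_in_i}$;
* its eigenvalue is $n_i^{-2}$-separated from the others in the block;
* the couplings $a$ adjacent to the block are at most $n_i$.

By (a), (b), superadditivity of entropy and Chebyshev's inequality, the expected number of bad vectors at all levels together is at most
$$C_hN\big(1/\log(1/\delta)+1/\log n\big).$$

A good vector $f$ with eigenvalue $\lambda$ satisfies $\|(J'-\lambda)f\|\le\epsilon_i:=2n_ie^{-\delta_in_i/2}$, where $J'$ is the matrix of its parent block. These vectors are orthonormal. So the number having half their mass on bad eigenvectors of $J'$ is at most twice the number of the latter.

For every other $f$, a good eigenvalue of $J'$ lies within $2\epsilon_i$ of $\lambda$. By separation, $f$ is within $Cn_{i+1}^2\epsilon_i$ of the corresponding eigenvector, up to sign. Distinct vectors $f$ give distinct eigenvectors.

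Iterate from level $0$ to the top. For small $\delta$ and large $n$, at most $\varepsilon N$ vectors are lost in expectation. The others move by at most $\sum_iCn_i^8\epsilon_i\le e^{-\delta n/3}$. ∎

## 4. Removing a soliton from a limit state

**Proposition 4.1.** Let $\mu$ be regular, $t_i\to\infty$ and $\mu_{t_i}\to\mu'$. Almost every ergodic component $\alpha$ of $\mu'$ has pure point spectrum and satisfies $\mathsf P^0_\alpha\ll\alpha\otimes\nu_\alpha$.

*Proof.* Assume $t_{i+1}\ge t_i+1$. Fix $\varepsilon>0$ and a large integer $\Delta$. We use the open chain of length $N$ started from $\mu$, the times $t_1,\dots,t_M$, and a partition of $[1,N]$ into blocks $B$ of length $R$. Limits are taken with $\Delta$ fixed, in the order $N\to\infty$, $M\to\infty$, $R\to\infty$.

**Step 1: cells.** With the conventions of Lemma 3.1, write the initial angles as $\varphi=\varphi^\circ+\Delta\xi$, where $\varphi^\circ\in(\Delta\mathbb Z)^N$ and $\xi\in[0,1)^N$. Let $\mathcal C=\sigma(\lambda,\varphi^\circ)$.

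Under the reference law of that lemma, the $\xi_k$ are independent given $\mathcal C$, with densities between $e^{-\Delta/N}$ and $e^{\Delta/N}$. The chain rule therefore gives
$$\mathbb E\,H\big(\operatorname{Law}(\xi\,|\,\mathcal C)\,\big|\,\text{uniform}\big)\le C_0N, \tag{4.1}$$
where $C_0$ does not depend on $\Delta$.

**Step 2: a block depends on few angles.** Let $G=G(B,i)$ be the set of $k$ whose eigenvector at time $t_i$, computed with $\xi=0$, has mass at most $1/R$ outside $B$. This set is $\mathcal C$-measurable, and $|G|\le2R$.

Apply Lemma 3.2 with $n=\lceil\sqrt R\rceil$, together with (H). Only $O(\sqrt R)$ orthonormal vectors can be concentrated within distance $n$ of a given block boundary. Hence $\mathbb E\sum_B|G(B,i)|=N-o(N)$.

By (H) and $\sum_j\psi_j(n)^2=1$, we have, for every value of $\xi$,
$$\sum_{j\notin G}\sum_{n\in B}\psi_j(n)^2\le R-|G|+2e^{2\Delta}. \tag{4.2}$$
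Let $\hat X=\hat X(B,i)$ be the configuration at time $t_i$ after setting $\xi_j=0$ for $j\notin G$. Let $d_n$ be $\Delta$ times the average of $\sum_{j\notin G}\psi_j(n)^2$ along the segment joining the two values of $\xi$. By (2.2),
$$|\hat q_n-q_n|\le d_n\le\Delta,\qquad|\hat p_n-p_n|\le e^\Delta(a_{n-1}+a_n)(d_{n-1}+d_n+d_{n+1}).$$
By (4.2), $\mathbb E\sum_B\sum_{n\in B}d_n=o(N)$. So $\hat X$, seen from a uniform site of a uniform block with $i$ uniform, converges in law to $\mu'$.

Define a measure $\mathbf P$ of mass $1-o(1)$ as follows. Choose $i$ and $k$ uniformly, require that $k\in G(B,i)$ for some $B$, and choose a root $n\in B$ with probability $\hat\psi_k(n)^2$.

The rooted law of $(\hat X,\lambda_k)$ is dominated by the law in the previous paragraph, with $\lambda$ drawn from the spectral measure at the root. It therefore tends to $\mu'(dX)\sigma_0(d\lambda)$. By Lemma 3.2 and (H), $\hat\psi_k^2$ is tight around the root. Every limit of $\hat\psi_k$ is thus a unit eigenvector. It follows that $\mu'$ has pure point spectrum and that the rooted triple converges in law to $\mathsf P_{\mu'}$.

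**Step 3: neighbours interact.** Call $(B,i)$ *$\delta$-active* if all distinct $j,k\in G(B,i)$ satisfy, along the true trajectory,
$$|\lambda_j-\lambda_k|\int_{t_i}^{t_i+1}\sum_n\psi_j(n)^2\psi_k(n)^2\,dt\ge\delta .$$
For fixed large $R$, we claim that the expected fraction of inactive blocks tends to zero with $\delta$. This holds uniformly in $i$, once $N$ is large.

By Markov's inequality, we may restrict to blocks where $|p_n|$ and $|r_n|$ at time $t_i$, and $\int_{t_i}^{t_i+1}p_n^2\,dt$, are bounded for $n$ in or adjacent to $B$. The eigenvalues in $G$ are then bounded. In the interior of $B$, the entries and eigenvectors are equicontinuous in time.

If there were no uniform $\delta$, we could pass to a limit in which either $\lambda_j=\lambda_k$, or $\psi_j\psi_k\equiv0$ in the interior of $B$. By (H), the limiting restrictions of $\psi_j,\psi_k$ to $B$ are nearly orthonormal at the initial time.

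In the first case, the Wronskian $(\lambda_j-\lambda_k)K_n(j,k)$ vanishes. The restrictions are then parallel, a contradiction.

In the second case, choose $n$ well inside $B$ with $\psi_k(n)\ne0$ initially. Then $\psi_j(n)=\dot\psi_j(n)=0$. Equation (2.1) and the eigenvalue equation give $\psi_j(n\pm1)=0$. So $\psi_j$ vanishes on $B$, again a contradiction.

**Step 4: neighbours carry bounded information.** Condition on $\mathcal C$. Let $\mathcal D(k|A)$ be the conditional relative entropy of $\xi_k$ given $(\xi_j)_{j\in A}$, with respect to the uniform law. It is nonnegative and increasing in $A$. For $k\in G(B,i)$, put $A_{k,i}=G(B,i)\setminus\{k\}$. We claim that
$$\mathbf P\big(\mathcal D(k|A_{k,i})>b\big)\le4C_0/b+o(1). \tag{4.3}$$

Call $i$ *bad for $k$* if $\mathcal D(k|A_{k,i})>b$, and let $m=2^{2R}$. Reveal the $\xi_j$ at independent uniform times in $[0,1]$, and expand (4.1) by the chain rule.

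Suppose $k$ has $m$ bad indices whose sets $A_{k,i}$ are pairwise disjoint. With probability at least $1/4$, one of these sets is fully revealed before time $1/2$ and $k$ is revealed afterwards. Such a $k$ contributes at least $b/4$ to (4.1). There are thus at most $4C_0N/b$ such $k$ in expectation.

For any other $k$, take a maximal disjoint family of bad sets. It has fewer than $m$ members, and its union has at most $2Rm$ elements. Every other bad set meets this union. By Lemma 2.1, a given pair $j,k$ belongs to at most $2/\delta$ active blocks $(B,i)$. So at most $m+4Rm/\delta$ indices are both bad and active for $k$. This bound does not depend on $M$. Letting $M\to\infty$ and then $\delta\to0$ proves (4.3).

**Step 5: the soliton is spread out.** Under $\mathbf P$, let $g$ be the conditional density of $\xi_k$ given $\mathcal C$ and $(\xi_j)_{j\in A_{k,i}}$, computed in the original chain. For $\hat\psi_k$, put
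$$\theta_n=\log\frac{K_n}{1-K_n},\qquad f_n=\theta_n-\theta_{n-1}.$$
Since $\tau_n$ is affine in $e^{\varphi_k}$, neither $\theta_n-\varphi_k$ nor the removed configuration $\hat X^0$ depends on $\varphi_k$. In particular,
$$\int_{\mathbb R}\hat\psi_k(n)^2\,d\varphi_k=f_n .$$

There is an integer $L$, independent of $\Delta$, such that the following hold together with probability at least $1-5\varepsilon-o(1)$.

* $g(\xi_k)\le L$. This follows from (4.3) and $\mathbb E\log^+g\le \mathcal D+1$.
* $f_n\le L$ at the root. This follows from the convergence to $\mathsf P_{\mu'}$.
* The root lies in a $\mathcal C$-measurable interval $\mathcal I_{k,i}$ of length $L\Delta$. For this, use Lemma 3.2 at scale $L\Delta$, choose the interval at $\xi=0$, and apply (H) twice. The mass outside it is at most $e^{4\Delta-cL\Delta}$.

Given $i,k,\mathcal C$ and $(\xi_j)_{j\in A_{k,i}}$, the probability that these events hold and that the root equals a specified $n$ is at most $L^2/\Delta$. So, on these events, the rooted law of $(\hat X^0,\lambda_k)$ is at most $L^3$ times its law seen from a uniform site of $\mathcal I_{k,i}$. The latter is translation invariant up to $2/(L\Delta)$ in total variation.

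Compactify each coordinate, take our limit, and then let $\Delta\to\infty$. We find that $\mathsf P^0_{\mu'}$, apart from mass $5\varepsilon$, is dominated by a finite translation-invariant measure. Summing such measures with suitable weights gives $\mathsf P^0_{\mu'}\ll\zeta$ for a finite translation-invariant measure $\zeta$ on $\Omega\times\mathbb R$.

The component $\alpha$ can be read from $X^0$ by left-genericity. Under $\zeta$, the conditional law of the configuration given $(\alpha,\lambda)$ is translation invariant and is carried by points generic for $\alpha$. It therefore equals $\alpha$. Disintegrating over $(\alpha,\lambda)$ completes the proof. ∎

## 5. The Gibbs equation

**Proposition 5.1.** A regular ergodic state $\mu$ with pure point spectrum and $\mathsf P^0_\mu\ll\mu\otimes\nu$ is a GGE.

*Proof.* We drop the subscript $\mu$. Since $\nu$ has no atoms, a fixed real number is almost surely not an eigenvalue.

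**Step 1: hidden symmetries.** For $\nu$-a.e. $\lambda$, the conditional law of $X^0$ is absolutely continuous with respect to $\mu$. So $D_\lambda^-$ is defined with positive $\mu$-probability, and hence almost surely by ergodicity. It commutes with translations, so $D^-_\lambda\mu$ is ergodic.

Now $X^\infty=D_\lambda^-X^0$ is right-generic both for $\mu$ and for $D_\lambda^-\mu$. These two states are therefore equal. So there is a set $\Sigma$ with $\nu(\Sigma)=1$ such that $D_x^\pm$ preserve $\mu$ for all $x\in\Sigma$. It also follows that the law of $(X^\infty,\lambda)$ is absolutely continuous with respect to $\mu\otimes\nu$.

**Step 2: approximation of the eigenvector.** For $\mu$-a.e. $Y$, the normalized solution at $x$ that is square summable at $-\infty$ is a measurable $\ell^2(-\infty,1]$-valued function of $x\in\Sigma$. It is therefore approximately continuous at Lebesgue-a.e. point of $\Sigma$. Since $\mathsf P^0\ll\mu\otimes d\lambda$, almost surely $\lambda$ is such a point for $Y=X^0$.

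By (2.3), insertion acts on sequences as a linear contraction of $\ell^2(-\infty,n]$. Hence $X$ has solutions $w^-$ at $x$ that tend to $\psi$ in each $\ell^2(-\infty,n]$, as $x\to\lambda$ along a set of density one. Using $X^\infty$, we likewise get solutions $w^+$ at $y$ that tend to $\psi$ in each $\ell^2[n,\infty)$. These statements hold $\mathsf M$-a.e.

**Step 3: two symmetries move one soliton.** Take $x=\lambda+\epsilon\tilde x$ and $y=\lambda+\epsilon\tilde y$, with $\tilde x,\tilde y$ distinct and nonzero. We claim that, under the convergence in Step 2,
$$D_x^-D_y^+X\to T_sX,\qquad e^s=(\tilde x/\tilde y)^2, \tag{5.1}$$
and that the squared unit eigenvectors at $\lambda$ also converge.

Normalize $w^\pm$ to equal $\psi$ at a site $n$ where $\psi(n)\neq0$. At that site,
$$W_n(w^-,w^+)=(x-\lambda)\sum_{m\le n}w^-_m\psi(m)+(y-\lambda)\sum_{m>n}w_m^+\psi(m).$$
Put $\beta=\tilde y/(\tilde x-\tilde y)$ and $\omega_n=W_n(w^-,w^+)/(x-y)$. Then $\omega_n\to K_n+\beta$ at this site, and hence at every site.

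The first transform has $c_n=\sum_{m>n}(w^+_m)^2\to1-K_n$, so $D_y^+X\to X^0$. By (2.3), the image of $w^-$ is square summable at $-\infty$, with partial sums of squares
$$c'_n=\sum_{m\le n}(w^-_m)^2+\frac{\omega_n^2}{c_n}\ \longrightarrow\ \beta^2\Big(1+e^s\frac{K_n}{1-K_n}\Big).$$
The second transform uses $c'$. This proves (5.1).

Next follow $\psi$, using $\omega^\psi_n=-\sum_{m>n}w_m^+\psi(m)$. By (2.3), its first image is a unit eigenvector. Its partial sums of squares are $K_n+(\omega_n^\psi)^2/c_n\to1$. Its partial inner products with the image of $w^-$ tend to $K_n-(K_n+\beta)=-\beta$.

Applying (2.3) again, the second image is a unit eigenvector whose partial sums of squares tend to
$$1-\frac{\beta^2}{\lim c_n'}=\frac{e^sK_n}{1-K_n+e^sK_n}.$$
These are the partial sums for $T_sX$, as claimed.

**Step 4: invariance.** For distinct $x,y\in\Sigma$, the map $D_x^-D_y^+$ preserves $\mu$ and almost surely keeps every eigenvalue. So $\mathsf M(F\circ D_x^-D_y^+)\le\mathsf M(F)$ for $F\ge0$.

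Take $F$ continuous, multiply it by $\chi((x-\lambda)/\epsilon,(y-\lambda)/\epsilon)$ with $0\le\chi\in C_c(\mathbb R^2)$, and integrate against $\epsilon^{-2}dx\,dy$ on $\Sigma^2$. The convergence (5.1) holds in measure in $(\tilde x,\tilde y)$. Fatou's lemma gives
$$\iint\chi(\tilde x,\tilde y)\,\mathsf M(F\circ T_s)\,d\tilde x\,d\tilde y\le\mathsf M(F)\iint\chi .$$
The function $s\mapsto\mathsf M(F\circ T_s)$ is lower semicontinuous. Hence $T_s\mathsf M\le\mathsf M$ for every $s$. Using $-s$ gives equality.

In the coordinates $(X^0,\lambda,\theta)$, this says that $\mathsf M=\zeta(dX^0,d\lambda)\,d\theta$. A translation changes $\theta$ by a function of $(X^0,\lambda)$, so $\zeta$ is translation invariant. Integrating $\psi(0)^2$ over $\theta$ gives
$$\mathsf P^0=\log(I_0/I_{-1})\,\zeta. \tag{5.2}$$
A nonzero solution cannot vanish at two consecutive sites. So (5.2) and its translate show that $\zeta$ is $\sigma$-finite and $\zeta\ll\mu\otimes\nu$. By ergodicity, its density depends only on $\lambda$. This is (1.2). ∎

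Propositions 4.1 and 5.1 prove **Theorem 1**.

For any GGE, (5.2) gives $\nu=\rho\,\mathbb E\log(I_0/I_{-1})$. The expectation is positive, and by the ergodic theorem it is the exponential decay rate of $I_{-n}$. By Oseledets' theorem it equals $2\gamma$. Thus $\nu=2\gamma\rho$.

This relation implies that $\gamma>0$ Lebesgue-a.e. Indeed, $\gamma$ is positive and harmonic in the upper half-plane, so $\liminf_{\epsilon\downarrow0}\gamma(\lambda+i\epsilon)/\epsilon>0$. At almost every zero of $\gamma$, this limit would be $\pi\nu(\lambda)=0$.

**Proof of Corollary 4.** Suppose it fails. Conditioning on $\mathcal R_N\in\mathcal F$ gives, along a subsequence, laws of relative entropy $O(N)$. This entropy is conserved. By Section 2.1, limit points of $\mathbb E\mathcal R_N$ are regular and stationary. So a limit of the laws of $\mathcal R_N$ is carried by $\mathcal F$, and its barycentre is a mixture of GGEs. By uniqueness of the ergodic decomposition, it is carried by mixtures of GGEs. This is a contradiction. ∎

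## 6. Proof of Theorem 2

Let $\mu$ be a GGE satisfying $(*)$, and let $\Lambda$ be the set of eigenvalues of $X$. For $S\subset\Lambda$, let $H_S$ be the closed span of the corresponding eigenvectors. Let $V_n=\ell^2(-\infty,n]$.

Call $S$ *admissible* if $V_0$ is the graph of a Hilbert–Schmidt operator $C:H_S\to H_{S^c}$. Equivalently, $V_0^\perp$ is the graph of $-C^*$. These are the usual charts of the Segal–Wilson Grassmannian.

**Step 1: admissible sets.** By (1.2), for all $n$ and $s>0$,
$$\mathbb E\sum_k\min\big(K_n(k),1-K_n(k)\big)^s<\infty. \tag{6.1}$$
Consider the determinantal process on $\Lambda$ with projection kernel $K_0$ [12]. By (6.1), a sample differs from $\{k:K_0(k)>1/2\}$ by a finite set. So its law is purely atomic.

If $S$ is an atom, the Fredholm determinants of $K_0|_S$ and $(1-K_0)|_{S^c}$ are positive, since they are the probabilities of containing $S$ and of being contained in $S$. Both operators are therefore invertible. Hence $V_0$ is a graph over $H_S$, with $K_0|_S=(1+C^*C)^{-1}$, and $S$ is admissible.

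Conversely, let $S$ be admissible. The sample contains $S$ with probability $\det(1+C^*C)^{-1}$. It almost surely does not contain $S\cup\{k\}$ for $k\notin S$, because $\psi_k-C^*\psi_k\in V_0^\perp$. Since $\det(1+C^*C)\le e^{\|C\|_{HS}^2}$, we conclude that
$$0<\sum_{S\text{ admissible}}e^{-\|C\|_{HS}^2}\le1. \tag{6.2}$$

**Step 2: a half-line matrix.** Fix an admissible $S$. Let $H$ be $H_{S^c}$, or $H_{S^c\cup\{j\}}$ with $j\in S$. For $n\ge0$, the space $E_n=V_n\cap H$ has dimension $n$ or $n+1$, respectively.

For $f\in E_{n+1}$, the restriction of $(J-i)^{-1}f$ to $[n+1,\infty)$ is a multiple of one fixed solution. So $(J-i)^{-1}$ maps a subspace of $E_{n+1}$ of codimension at most one into $E_n$. By counting dimensions, this map is onto. Therefore
$$E_n\subset\operatorname{dom}J,\qquad JE_n\subset E_{n+1}. \tag{6.3}$$

Take $H=H_{S^c}$ and unit vectors $e_n\in E_n\ominus E_{n-1}$. The matrix of $J$ in these vectors is tridiagonal. Its off-diagonal entries are nonzero, since no eigenvector is supported on a half-line. Up to signs, its entries are thus the Jacobi coefficients of
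$$\sigma^+=\sum_{k\notin S}\langle e_1,\psi_k\rangle^2\delta_{\lambda_k}.$$

We claim that these coefficients are right-generic for $\mu$. Write $P$ for orthogonal projections. The operator $(1-P_{V_0})P_{H_S}$ is compact, so $\|(1-P_{V_n})P_{H_S}\|\to0$. Since $E_n=V_n\ominus P_{V_n}H_S$, we get
$$P_{E_n}=P_{V_n}-P_{H_S}+o(1)$$
in norm. Thus $\|e_n-\delta_n\|\to0$ for suitable signs.

The $3\times3$ blocks of $(J-i)^{-1}$ centred at $n$ in the two orthonormal systems are therefore asymptotically equal. Such a block has positive definite imaginary part, and the middle column of its inverse is $(a_{n-1},p_n-i,a_n)$. By the ergodic theorem for $X$, the two coefficient sequences differ by a quantity tending to zero in density. This proves the claim.

**Step 3: $C$ is a Cauchy matrix.** For $j\in S$, (6.3) shows that $(J-\lambda_j)(\psi_j+C\psi_j)$ lies in $V_1\cap H_{S^c}=\mathbb Re_1$. Hence
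$$C_{kj}=\frac{\alpha_j\beta_k}{\lambda_k-\lambda_j},\qquad \beta_k\propto\langle e_1,\psi_k\rangle .$$
All $\alpha_j$ and $\beta_k$ are nonzero, since no eigenvector lies in $V_0$ or $V_0^\perp$.

The reflected argument gives $\alpha_j\propto\langle e',\psi_j\rangle$ for a vector $e'$ supported on $[0,\infty)$. So $\alpha_j^2\le\text{const}\cdot(1-K_{-1}(j))$, and (6.1) gives $\sum|\alpha_j|^{1/2}<\infty$. Normalize by $\sum\alpha_j^2=1$. Then
$$\|C\|_{HS}^2=\sum_k\beta_k^2\Psi(\lambda_k),\qquad\Psi(\lambda)=\sum_{j\in S}\frac{\alpha_j^2}{(\lambda-\lambda_j)^2}.$$
We have $\Psi\ge c/(1+\lambda^2)$ and
$$\Psi^{1/4}\le\sum_j|\alpha_j|^{1/2}|\lambda-\lambda_j|^{-1/2}\in L^1+L^\infty.$$
By $(*)$ and the inequality $\rho\log(F/\rho)\le F$, it follows that
$$\int\rho\,|\log\Psi|\,d\lambda<\infty. \tag{6.4}$$

**Step 4: the weights are Poisson.** Give $(X,S)$ the measure $\mu(dX)e^{-\|C\|^2_{HS}}$. It is finite and nonzero by (6.2). Put $Y=\{(\lambda_j,\alpha_j^2)\}_{j\in S}$ and $\Pi=\{(\lambda_k,\beta_k^2)\}_{k\notin S}$.

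Let $X'=\operatorname{Ins}_{\lambda,\theta}X$. By (2.3), its eigenvalues are $\Lambda\cup\{\lambda\}$, and
$$K_0(j,k)=K_0'(j,k)+\frac{K_0'(j,\lambda)K'_0(k,\lambda)}{1-K_0'(\lambda)} .$$
So $1-K_0$ is the Schur complement of the projection $1-K_0'$ at $\lambda$. In eigenvector coordinates, $V_0^\perp(X)$ is thus the hyperplane of $V_0^\perp(X')$ on which the $\lambda$-coordinate vanishes.

It follows that $S\subset\Lambda$ is admissible for $X'$ exactly when it is admissible for $X$, and that $C'$ is $C$ with one extra row. So $Y$ is unchanged and $\Pi$ gains one point $(\lambda,w)$. With $b_j=\alpha_j/(\lambda-\lambda_j)$,
$$\frac1{1+e^\theta}=\big((1+C'C'^*)^{-1}\big)_{\lambda\lambda}=\frac1{1+w\langle b,(1+C^*C)^{-1}b\rangle}.$$
Hence $d\theta=dw/w$.

Equation (1.2) now becomes the Mecke equation for $\Pi$ given $Y$. By Mecke's theorem [11, Thm. 4.1], $\Pi$ is conditionally Poisson with intensity $e^{-w\Psi(\lambda)}\rho(\lambda)\,d\lambda\,dw/w$.

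Two Poisson laws are equivalent if their intensities are equivalent and have finite Hellinger distance [18]. Here
$$\int_0^\infty\big(e^{-w\Psi/2}-e^{-w/2}\big)^2\frac{dw}w=\log\frac{(1+\Psi)^2}{4\Psi}\le|\log\Psi| .$$
By (6.4), the conditional law of $\Pi$ is equivalent to the Poisson law in Theorem 2. By Step 2, the Jacobi coefficients under the latter law are almost surely generic for $\mu$. That law depends only on $\rho$, so $\mu$ does too. ∎

## 7. Proof of Theorem 3

For a regular i.i.d. state, $\gamma>0$ everywhere by Furstenberg's theorem. Since $\gamma$ is continuous and tends to infinity, $\rho\le C\nu$. So $(*)$ holds by Section 3.

Now take a general $\mu$ as in the theorem, and denote its quantities by $\nu_*,\bar r_*,\gamma_*,\rho_*$. Suppose that $T^{-1}\int_0^T\mu_t\,dt\to\mu'$ along a sequence $T\to\infty$. The state $\mu'$ is regular and stationary. Decompose it into components $\alpha$ that are ergodic for the joint space-time action, and write $\langle\cdot\rangle$ for the average over $\alpha$.

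Spatial averages of conserved densities are almost surely constant under each $\alpha$. By Theorem 1 and Section 5, $\alpha$ therefore satisfies (1.2) with a single activity $\rho=\nu/2\gamma$. Conservation and Fatou's lemma give
$$\langle\nu\rangle=\nu_*,\qquad \ell:=\bar r_*-\langle\bar r\rangle\ge0 .$$
We must show that $\rho=\rho_*$ for almost every $\alpha$.

### 7.1 Heights

For continuous $f$ with $|f|\le C(1+|\lambda|)^{1/4}$, put
$$Q_f(n)=f(J)_{nn},\qquad \mathcal J_f(n)=a_nf(J)_{n,n+1}.$$
By (2.2) and approximation by open chains, $\dot Q_f(n)=\mathcal J_f(n-1)-\mathcal J_f(n)$. Define $\mathcal N^f_n(t)$ by
$$\mathcal N^f_n-\mathcal N^f_{n-1}=Q_f(n),\qquad\dot{\mathcal N}^f_n=-\mathcal J_f(n),\qquad\mathcal N^f_0(0)=0.$$
Fix $q_0(0)=0$. A *height* is a field $F_n(t)=\mathcal N^g_n(t)+c_1q_n(t)+c_2t$. Set
$$\Gamma_n=Q_f(n)\dot F_n+\mathcal J_f(n)(F_{n+1}-F_n).$$

Let $\mathcal E_n=1+p_n^2+a_{n-1}^2+a_n^2$. Then $|Q_f(n)|\le C\mathcal E_n^{1/8}$ and $|\mathcal J_f(n)|\le Ca_n\mathcal E_n^{1/8}$. In $\Gamma_n$, the stretch $r_n$ occurs only multiplied by $a_n$. Hence $|\Gamma_n|\le C(\mathcal E_n+\mathcal E_{n+1})^{3/4}$, which is uniformly integrable.

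Let $\Phi\in C_b^2$ and $\Phi_n=\Phi(F_n/T)$. Summation by parts gives
$$\frac d{dt}\sum_{n=1}^m\Phi_nQ_f(n)=\frac1T\sum_{n=1}^m\Phi'(F_n/T)\Gamma_n+\Phi_1\mathcal J_f(0)-\Phi_{m+1}\mathcal J_f(m)+O_{L^1}(m/T^2). \tag{7.1}$$

For a component $\alpha$, define a signed measure $\mathsf j$ by $\mathsf j(f)=\alpha(\mathcal J_f(0))$. Put
$$F_x=\alpha(F_1-F_0),\qquad F_t=\alpha(\dot F_0),\qquad\{F,G\}=F_xG_t-F_tG_x.$$
Time averages of currents are translation invariant, and hence constant under $\alpha$. So $F_{\lfloor Tx\rfloor}(Ts)/T\to xF_x+sF_t$ in probability. Integrate (7.1) over $[0,T]$ with $m=\lfloor T\rfloor$ and with $\Phi$ equal to the identity on a large interval. This gives
$$\alpha(\Gamma_0)=\nu(f)F_t+\mathsf j(f)F_x=\{\mathcal N^f,F\}. \tag{7.2}$$
In particular, all brackets of heights are integrable over $\alpha$.

### 7.2 Currents in a component

Let $\bar p=\alpha(p_0)$, and define
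$$\eta(\lambda)=\frac{\lambda-\bar p}2+U_{\mathsf j}(\lambda),\qquad v=\frac\eta\gamma,\qquad\mathcal W(\lambda,x)=4\gamma(\lambda)\gamma(x)\frac{v(x)-v(\lambda)}{x-\lambda}.$$
Part (a) below is the collision rate formula; compare [17].

**Lemma 7.1.**

(a) $\mathsf j=2\eta\rho=v\nu$.

(b) $\mathcal W\ge0$ almost everywhere.

(c) For $\nu$-a.e. $\lambda$, we have $\mathcal W(\lambda,\cdot)\le4\gamma(\lambda)$, and $\mathcal W(\lambda,x)$ has a strictly positive approximate limit as $x\to\lambda$.

*Proof.* (a) Take $\operatorname{Im}z>0$. Let $u$ be the solution square summable at $-\infty$, and put
$$I_n=\sum_{m\le n}|u_m|^2,\qquad y_n=a_n\operatorname{Re}(u_n\bar u_{n+1})/I_n.$$
The eigenvalue equation gives $|y_n|\le|z-p_n|+a_{n-1}$.

In an open chain, take $u_n=e^{q_n/2}\det(z-J_{<n})$. Then $e^{-zt/2}u$ solves (2.1), so $\partial_t\log I_n=\operatorname{Re}z-y_n$. Also,
$$\log I_n=q_n+2\operatorname{tr}\log|z-J_{\le n}|+\log\|(z-J_{\le n})^{-1}\delta_n\|^2 .$$
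Removing the coupling $a_n$ changes $\log|z-J|$ by at most $2a_n/\operatorname{Im}z$ in trace norm, by integrating the resolvent identity. Hence
$$\Big|\log I_n-q_n-2\sum_{m\le n}Q_{\log|z-\cdot|}(m)\Big|\le C_z\mathcal E_n^{1/2}. \tag{7.3}$$
Integrate the time derivative of the expression inside the absolute value over $[0,T]$. Pass to infinite volume, divide by $T$, and let $T\to\infty$. We obtain
$$\alpha(y_0)=\operatorname{Re}z-\bar p+2U_{\mathsf j}(z).$$

Now let $z=\lambda+i\epsilon$ with $\gamma(\lambda)>0$. Normalize $u_z$ to agree with $u_\lambda$ at a site $n$ where the latter is nonzero. Then $\lambda$ is not an eigenvalue of $J_{<n}$, so
$$u_z-u_\lambda=i\epsilon(J_{<n}-z)^{-1}u_\lambda\to0\quad\text{in }\ell^2(-\infty,n).$$
Thus $\alpha(y_0)=2\eta(\lambda)$ for almost every real $\lambda$.

After insertion, the new eigenvector has current $y_0e^\theta/(1+e^\theta)^2$ at site $0$. Its integral over $\theta$ is $y_0$. So (1.2) gives (a).

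(b) Take typical $\lambda>\lambda'$. Evolve the corresponding solutions $u,u'$ by (2.1). Letting $\epsilon\to0$ as in (a) shows that they remain square summable at $-\infty$, with $\partial_t\log I_n=-y_n$. By the ergodic theorem, for $|n|,t=O(T)$,
$$\log\frac{I_n(t)}{I_0(0)}=2\gamma(\lambda)\big(n-v(\lambda)t\big)+o(T)$$
in probability. The same holds for $I'$.

Insert both solitons. This gives another solution of the Toda lattice [19, Ch. 14], whose two new eigenvectors decay exponentially and obey Lemma 2.1. Let $\omega_n=\sum_{m\le n}u_mu'_m$. By (2.3), the eigenvector at $\lambda$ satisfies
$$I_n\Big(1-\frac{\omega_n^2}{I_nI_n'}\Big)\le\frac{K_n}{1-K_n}=I_n-\frac{\omega_n^2}{1+I_n'}\le I_n,$$
and symmetrically for $\lambda'$. The factor in parentheses is positive, and its law does not depend on $(n,t)$. So on scale $T$ the two eigenvectors are concentrated at points moving with speeds $v(\lambda)$ and $v(\lambda')$.

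Suppose $v(\lambda)<v(\lambda')$. Choose the phases so that $\lambda$ starts at a small macroscopic distance to the right of $\lambda'$. By time $T$ their order is reversed. This contradicts the monotonicity in Lemma 2.1.

(c) Apply (7.2) with $F=\mathcal N^g$, exchange $f$ and $g$, and subtract. The eigenvalue equation, used as in Lemma 2.1, gives
$$(\lambda-\lambda')\,\mathbb E_\alpha[\sigma_0(d\lambda)\sigma_0(d\lambda')]=2\big(v(\lambda)-v(\lambda')\big)\nu(d\lambda)\nu(d\lambda').$$
The measure $\mathbb E_\alpha[\sigma_0\otimes\sigma_0]$ has marginal $\nu$. Since the spectrum is pure point, its diagonal part is $d(\lambda)\nu(d\lambda)$ with $d>0$ $\nu$-a.e. Therefore
$$b_\lambda(d\lambda')=2\,\frac{v(\lambda')-v(\lambda)}{\lambda'-\lambda}\,\nu(d\lambda')$$
is a positive measure of mass $1-d(\lambda)$.

By (a),
$$2\eta(x)-2v(\lambda)\gamma(x)=x+\text{const}+\int(\lambda'-\lambda)\log|x-\lambda'|\,b_\lambda(d\lambda').$$
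The left side vanishes at $x=\lambda$. Subtracting that value gives
$$\frac{\mathcal W(\lambda,x)}{2\gamma(\lambda)}=1+\int\frac{\log|1-s|}{s}\,b_\lambda(d\lambda'),\qquad s=\frac{x-\lambda}{\lambda'-\lambda}.$$
The integrand is at most $1$. It tends to $-1$ as $s\to0$, and its absolute value has bounded averages over intervals centred at $0$. So the right side is at most $2$ and has approximate limit $d(\lambda)>0$. ∎

### 7.3 The macroscopic profile stays flat

For $\chi\in C_c(\mathbb R)$, the potential $U_{\chi\rho_*}$ is continuous by $(*)$. Define heights
$$\mathcal L^\chi=\rho_*(\chi)\,q+\mathcal N^{2U_{\chi\rho_*}}-\rho_*(\lambda\chi)\,t,\qquad\Xi^\chi=\mathcal N^\chi-\mathcal L^\chi .$$
By Lemma 7.1(a), the mean gradients of $\mathcal N^\chi$ and $\mathcal L^\chi$ under $\alpha$ are, respectively,
$$\int(2\gamma,-2\eta)\,\chi\rho\,d\lambda\quad\text{and}\quad\int(2\gamma,-2\eta)\,\chi\rho_*\,d\lambda. \tag{7.4}$$
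Under $\mu$, the ergodic theorem and $\nu_*=2\gamma_*\rho_*$ give $\Xi^\chi_n(0)=o(|n|)$.

**Lemma 7.2.** Under $\mu$, we have $\Xi^\chi_{\lfloor Tx\rfloor}(Ts)/T\to0$ in probability, for all $x\in\mathbb R$ and $s\in[0,1]$.

*Proof.* We may assume $\chi\ge0$. Fix $s$. The rescaled heights have bounded expected local variation in $x$. We can therefore pass to joint limits in law in $L^1_{loc}$, for any countable family of test functions.

Write the limits as $\Xi(x)=\mathcal N(x)-\mathcal L(x)$. They have these properties:

* $\Xi(x)$ and $\mathcal N(x)-x\nu_*(\chi)$ are jointly stationary in $x$.
* $\mathcal N$ is Lipschitz and nondecreasing.
* $\mathcal L$ is nondecreasing. This follows from (7.3), the monotonicity of $I_n$, and the uniform convergence of $U_{\chi\rho_*}(\cdot+i\epsilon)$ as $\epsilon\to0$.

Suppose that the support of $\chi$ has diameter at most $\delta$. Lemma 7.1 gives $0\le\rho(\lambda)\mathcal W\le2\nu(\lambda)$. By (7.4),
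$$\big\langle|\{\mathcal N^\chi,\Xi^\chi\}|\big\rangle\le2\delta\,\nu_*(\chi)\rho_*(\chi)=:\varepsilon_\chi .$$

Use (7.1) with $f=\chi$, $F=\Xi^\chi$, $m=\lfloor LT\rfloor$, $\Phi(0)=0$ and $|\Phi'|\le1$. Integrate over $[0,sT]$, divide by $m$, and take expectations. The boundary currents contribute $O(1/L)$.

The factor $\Phi'(F_n/T)$ is asymptotically constant on space-time boxes of fixed size. By uniform integrability, we may replace $\Gamma$ by its average over such a box. Let $T\to\infty$, then let the box grow, using the ergodic theorem under $\mu'$ and (7.2). The bulk term is then at most $\varepsilon_\chi$. Finally let $L\to\infty$ and $\Phi\to|\cdot|$. We obtain
$$\mathbb E\int_0^1|\Xi|\,d\mathcal N\le\varepsilon_\chi. \tag{7.5}$$

Since $\mathcal L$ is nondecreasing, the upward variation of $\Xi|\Xi|/2$ on $[0,x]$ is at most $\int_0^x|\Xi|\,d\mathcal N$. By stationarity, the positive and negative parts of its increment have equal means. Hence
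$$\mathbb E|\Xi(x)-\Xi(0)|\le C\sqrt{x\varepsilon_\chi}.$$

Write an arbitrary $\chi\geq 0$ as a sum of nonnegative $\chi_i$ with supports of diameter at most $\delta$. Cauchy–Schwarz gives $\sum_i\sqrt{\varepsilon_{\chi_i}}=O(\sqrt\delta)$. Letting $\delta\to0$ shows that each $\Xi^\chi$ is constant in $x$.

Now use (7.5) over long intervals, on which $\mathcal N^{\chi_i}$ has asymptotic slope $\nu_*(\chi_i)$. This gives $\mathbb E|\Xi^{\chi_i}|\le2\delta\rho_*(\chi_i)$. (If $\nu_*(\chi_i)=0$, then $\Xi^{\chi_i}$ vanishes identically.) Summing over $i$ and letting $\delta\to0$ gives $\Xi^\chi=0$. ∎

### 7.4 Conclusion

Use (7.1) once more, with general $f$, with $F=\Xi^{\chi'}$, and with $\Phi(0)=0$ and $\Phi'(0)=1$. Lemma 7.2 and (7.2) give
$$\big\langle\{\mathcal N^f,\Xi^{\chi'}\}\big\rangle=0.$$
We also have $\langle\Xi_x^{\chi'}\rangle=\ell\rho_*(\chi')$. When $\rho_*(\chi)=0$, the height $\Xi^\chi$ has the form $\mathcal N^f+\rho_*(\lambda\chi)t$. Hence the antisymmetric form
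$$\big\langle\{\Xi^\chi,\Xi^{\chi'}\}\big\rangle+\ell\big(\rho_*(\lambda\chi)\rho_*(\chi')-\rho_*(\chi)\rho_*(\lambda\chi')\big)$$
vanishes whenever $\rho_*(\chi)=0$. An antisymmetric form whose kernel has codimension at most one is zero.

Put $g=\rho-\rho_*$. By (7.4), we obtain, for almost every $(\lambda,x)$,
$$\big\langle\mathcal W(\lambda,x)\,g(\lambda)g(x)\big\rangle=-\ell\rho_*(\lambda)\rho_*(x)\le0. \tag{7.6}$$
To justify Fubini's theorem here, take nonnegative test functions supported in disjoint intervals and expand $g(\lambda)g(x)$. Each of the four terms has a fixed sign by Lemma 7.1(b), and its integral is an integrable bracket.

By (7.6), the average of the positive part of $\mathcal Wg(\lambda)g(x)$ is at most the average of its negative part. By Lemma 7.1, the negative part is bounded by
$$2\nu(\lambda)\mathbf 1_{g(\lambda)>0}\,g^-(x)+2\nu(x)\mathbf 1_{g(x)>0}\,g^-(\lambda).$$

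Integrate over $\lambda,x\in\{\rho_*\le L\}$ against $(2\epsilon)^{-1}\mathbf 1_{|x-\lambda|<\epsilon}$. On this set $g^-\le L$. As $\epsilon\to0$, the integral of the negative part tends to zero, by Lebesgue differentiation and dominated convergence. So the integral of the positive part does too.

By Fatou's lemma and the positive limit in Lemma 7.1(c), $g=0$ almost everywhere on $\{\rho>0\}$. In particular $\rho\le\rho_*$. But then
$$\nu_*=\langle2\gamma\rho\rangle\le\rho_*\langle2\gamma\rangle=\rho_*(2\gamma_*-\ell)\le\nu_* .$$
Since $\gamma>0$ almost everywhere, we conclude that $\rho=\rho_*$ and $\ell=0$.

By Theorem 2, $\mu'=G_{\rho_*}$. This state is stationary and has the conserved quantities of $\mu$. Since $\mu'$ was an arbitrary limit point, the time averages of $\mu_t$ converge to $G_{\rho_*}$.

Finally, all $\mu_t$ lie in the compact convex set $\{h\le h(\mu)\}$. The ergodic state $G_{\rho_*}$ is an extreme point of this set. So the law of $\mu_t$, for $t$ uniform in $[0,T]$, converges to the point mass at $G_{\rho_*}$. This is convergence outside a set of times of density zero. ∎

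The proofs give no rate of convergence. I also leave open whether the exceptional times in Theorem 3 can be removed, and whether uniqueness can fail without $(*)$.
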